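\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\gn}{\mathfrak n}
\newcommand{\tH}{\widetilde H}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\crk}{\operatorname{corank}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Algebraic cycles in congruence towers of Shimura varieties}
\author{Claude}
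\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that algebraic cycles span a vanishing proportion of the cohomology in the $p$-power congruence tower of any Shimura variety of abelian type, with a power saving in the volume. For compact Picard modular surfaces attached to Hermitian forms, we show that the exact growth exponent of the Picard number at split level is $3/4$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the proportion of the cohomology of a Shimura variety that is spanned by algebraic cycles when the level is large. Let $G_1$ be a semisimple group over $\Q$ of dimension $\delta$, and let $(G_1,D)$ be a connected Shimura datum of abelian type, with $D$ of complex dimension $d>0$. Let $\Gamma\subset G_1(\Q)$ be a neat congruence subgroup acting on $D$, and fix an embedding $G_1\subset GL_N$ under which $\Gamma$ is integral. For a prime $p$, let $\Gamma(p^k)$ be the kernel of reduction modulo $p^k$, and put $Y(p^k)=\Gamma(p^k)\backslash D$. This is a smooth quasi-projective variety with a canonical model over a number field. We do not assume that it is compact.

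For a smooth variety $Y$ over a number field, let $a^j(Y)$ be the dimension of the subspace of $H^{2j}(Y(\C),\Q)$ spanned by algebraic cycles. Let $t^j(Y)$ be the dimension of the space of Tate classes in $H^{2j}(Y_{\Qb},\Q_p(j))$, by which we mean the classes fixed by some open subgroup of the Galois group. Then $a^j(Y)\le t^j(Y)$.

\begin{theorem}\label{main}
For every prime $p$ and every $j$, we have
\[
a^j(Y(p^k))\le t^j(Y(p^k))\ll \vol(Y(p^k))^{1-1/\delta},
\]
with an implied constant independent of $k$.
\end{theorem}

The content of the theorem is the case $2j=d$. In other degrees the Betti numbers themselves obey this bound, by the method of Calegari and Emerton \cite{CE}. In the middle degree the Betti number grows like the volume, and so does the Hodge number $h^{j,j}$, so neither topology nor Hodge theory gives any saving. The statement can also fail after reduction modulo a prime. At an inert prime, Tate classes fill a positive proportion of the middle cohomology of a Hilbert modular variety of even dimension; see \cite{TX}.

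The conjectural description of the cohomology of Shimura varieties suggests that Tate classes in the middle degree should come only from automorphic forms lifted from smaller groups, and should therefore be rare. Such classes have been analysed for Hilbert modular surfaces \cite{HLR,Kl,MR}, for Picard modular surfaces \cite{BR}, for certain Hilbert modular varieties of higher dimension \cite{GH,Ra}, and for $GL_2\times GSp_4$ \cite{Sw}. These works study the Galois representation attached to each form, and rely on cases of functoriality that are special to the group at hand. For a general group, the corresponding functoriality is open. We know of no earlier bound of the form $o(\vol)$ in the middle degree for Siegel modular varieties of large genus, or for unitary Shimura varieties of general signature. The proof of Theorem \ref{main} uses no functoriality and no information about the images of automorphic Galois representations.

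When the lifts can be classified, they can also be counted. Let $E/F$ be a CM extension with $F\neq\Q$, and let $U$ be the unitary group of a Hermitian form in three variables that has signature $(2,1)$ at one real place and is definite at the others. Fix a sufficiently large finite set $\Sigma$ of finite places of $F$, and a neat compact open subgroup $K=\prod K_v$ that is hyperspecial outside $\Sigma$. Let $\gn$ run over the ideals whose prime factors lie outside $\Sigma$ and split in $E$. Write $Y(\gn)$ for the connected compact ball quotient of principal level $\gn$, so that $a^1(Y(\gn))$ is its Picard number.

\begin{theorem}\label{picard}
We have $a^1(Y(\gn))\ll_\epsilon\vol(Y(\gn))^{3/4+\epsilon}$. If the groups $K_v$ for $v\in\Sigma$ are small enough, then also $a^1(Y(\gn))\gg_\epsilon\vol(Y(\gn))^{3/4-\epsilon}$.
\end{theorem}

Thus a power saving is the right shape for Theorem \ref{main}, although we do not expect its exponent to be optimal. Theorem \ref{main} does not cover general sequences of levels, and when $d>2$ it says nothing about Hodge classes that are not known to be Tate classes.

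\subsection{Outline of the proof}

Frobenius acts on a Tate class through roots of unity, and the Eichler--Shimura relation turns this into a condition on Satake parameters. The condition has Plancherel measure zero. However, the orders of these roots of unity grow with the level, so the parameters satisfying it are dense, and equidistribution in the level aspect gives no information. We get around this by moving the problem to the weight aspect, where the roots of unity disappear.

We first show that there is a single number field $L$ such that every Tate class in the tower is defined over its maximal abelian extension $L^{\rm ab}$ (Proposition \ref{field}). Being fixed by $\Gal(\Qb/L^{\rm ab})$ is a closed condition in completed cohomology. The classes that satisfy it therefore generate an admissible Banach representation $B$ on which $\Gal(\Qb/L)$ acts through an abelian group. As in \cite{CE}, it is enough to prove that $B$ has corank zero.

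Suppose that the corank is positive. We show that at one fixed level, a positive proportion of the cohomology with coefficients in a large algebraic representation $V_\lambda$ is then made up of Galois characters. Over a fixed extension of $L$, these characters are congruent to $1$ modulo $p^2$, so they are determined by their Hodge--Tate weights. There are only boundedly many such weights for each $\lambda$. Hence a single Frobenius eigenvalue accounts for a positive proportion of the cohomology, which contradicts Plancherel equidistribution in the weight aspect.

Several of these steps have precedents. Nekov\'a\v r \cite{Ne} used the Eichler--Shimura relation to constrain the Galois action on cohomology. Marshall \cite{Ma1} and Fu \cite{Fu} used completed cohomology to obtain bounds in the weight aspect, and Proposition \ref{rank}(b) extends part of Fu's result for products of $SL_2$ to all semisimple groups, along a suitable sequence of weights. The uniform congruence in Section \ref{control} is in the spirit of Pan's note \cite{Pa}. Theorem \ref{picard} is proved separately, by combining the work of Blasius and Rogawski \cite{BR} with the method of counting endoscopic forms due to Marshall \cite{Ma2} and Marshall--Shin \cite{MS}.

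\section{Notation}\label{notation}

For a subfield $L\subset\Qb$ we write $\Gal_L=\Gal(\Qb/L)$. Cohomology of varieties is \'etale cohomology over $\Qb$. We fix an isomorphism $\Qb_p\simeq\C$.

By the definition of abelian type, there is a Shimura datum of Hodge type with group $G$, and a central isogeny $G^{\rm der}\to G_1$ that identifies the two connected domains. Let $Z$ be the centre of $G$, $W$ its Weyl group, $\nu$ the number of positive roots, $\rho$ half their sum, and $\mu$ the Hodge cocharacter. As $d>0$, the cocharacter $\mu$ is not central.

Let $\cE/\Q_p$ be a finite extension that splits $G$, with ring of integers $\cO$ and uniformizer $\varpi$. Let $\cG$ be the split model of $G^{\rm ad}$ over $\cO$. Choose a uniform open subgroup $J\subset G^{\rm der}(\Q_p)$ that injects into the kernel of $\cG(\cO)\to\cG(\cO/p^2)$. Put $J_k=J^{p^k}$, so that $[J:J_k]=p^{k\delta}$. Choose a torsion-free compact open subgroup $K_Z\subset Z(\Q_p)$ and a neat compact open subgroup $K^p=\prod_{\ell\ne p}K_\ell$ of $G(\A_f^p)$.

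Let $X_k$ be the Shimura variety for $G$ of level $K^pK_ZJ_k$. Then $X_k\to X_0$ is a torsor under $J/J_k$ that is defined over the reflex field. If $K^p$ and $J$ are small enough, a connected component of $X_k$ is a finite \'etale cover of $Y(p^k)$ for every $k$. Pullback under a finite cover is injective and preserves Tate classes, and strong approximation gives $\vol(Y(p^k))\asymp p^{k\delta}$. Theorem \ref{main} therefore follows from the bound
\begin{equation}\label{goal}
t^j(X_k)\ll p^{k(\delta-1)}.
\end{equation}

For a dominant weight $\lambda$ of $\cG$, let $V_\lambda$ be the irreducible representation over $\cE$ of highest weight $\lambda$. We use the same symbol for the associated local system on $X_0$. By a \emph{ray} we mean a sequence $\lambda_n=\lambda_0+2nm\rho$, where $\lambda_0$ is dominant and $m\ge1$ is a fixed integer. Along a ray we write $V_n=V_{\lambda_n}$. The Weyl dimension formula gives $\dim V_n\asymp n^\nu$.

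Let $S$ be a finite set of primes containing $2$, $p$, and all $\ell$ for which $K_\ell$ is not hyperspecial. We call $\ell$ \emph{good} if $\ell\notin S$ and $G$ is split over $\Q_\ell$. For good $\ell$, let $\cH_\ell$ be the spherical Hecke algebra. Its characters are given by Satake parameters $\xi\in\widehat T/W$, where $\widehat T$ is the dual torus. The Hecke polynomial $P_\ell(t)\in\cH_\ell[t]$ is defined by
\[
P_\ell(\xi,t)=\prod_{\beta\in W\mu}\bigl(t-\ell^{d/2}\beta(\xi)\bigr).
\]
Its degree $r=|W\mu|$ does not depend on $\ell$. Some conventions replace $\mu$ by $-\mu$ here, which makes no difference to us.

Finally, let $\Lambda=\cO[[J]][1/p]$, which is a Noetherian domain. Duality $B\mapsto B^*$ identifies admissible Banach representations of $J$ over $\cE$ with finitely generated $\Lambda$-modules, and closed invariant subspaces of admissible representations are admissible \cite{ST}. The corank of $B$ is the rank of $B^*$.

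\section{Completed cohomology of the tower}

We recall the properties of completed cohomology that we need; see \cite[\S\S2.1, 2.4]{Em} and \cite{CE}. The space
\[
\tH^b=\Bigl(\varprojlim_m\varinjlim_k H^b(X_k,\cO/p^m)\Bigr)[1/p]
\]
is an admissible representation of $J$. It carries actions of the Galois group of the reflex field and of the algebras $\cH_\ell$, which commute with each other and with $J$. The Galois group preserves the unit ball, and acts with open stabilizers on its reduction modulo any power of $p$. For every finite dimensional continuous representation $V$ of $J$ there is a Hochschild--Serre spectral sequence
\begin{equation}\label{HS}
H^a(J,\tH^b\otimes V)\Longrightarrow H^{a+b}(X_0,V),
\end{equation}
which respects the Galois and Hecke actions. The same holds with $J_k$ and $X_k$ in place of $J$ and $X_0$.

The next proposition says that the corank can be read off in either the level or the weight aspect. We prove it in Section \ref{kernels}.

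\begin{prop}\label{rank}
Let $\mathcal B$ be a finite set of admissible representations of $J$. For $B\in\mathcal B$, put $c_0(B)=\crk B$, and $c_a(B)=0$ if $a>0$.
\begin{enumerate}
\item[(a)] We have $\dim H^a(J_k,B)=c_a(B)p^{k\delta}+O(p^{k(\delta-1)})$ for all $a$ and all $B\in\mathcal B$.
\item[(b)] There is a ray along which $\dim H^a(J,B\otimes V_n)=c_a(B)\dim V_n+O(n^{\nu-1})$ for all $a$ and all $B\in\mathcal B$.
\end{enumerate}
\end{prop}

\begin{cor}\label{edge}
\leavevmode
\begin{enumerate}
\item[(a)] The kernel of $H^d(X_k,\cE)\to\tH^d$ has dimension $O(p^{k(\delta-1)})$.
\item[(b)] If $i\neq d$, then $\dim H^i(X_k,\cE)\ll p^{k(\delta-1)}$.
\item[(c)] If $\mathcal B$ contains every $\tH^b$, then along the ray of Proposition \ref{rank} the cokernel of $H^d(X_0,V_n)\to(\tH^d\otimes V_n)^J$ has dimension $O(n^{\nu-1})$.
\end{enumerate}
\end{cor}

\begin{proof}
The kernel and cokernel of an edge map of \eqref{HS} are filtered by subquotients of terms with $a>0$. This gives (a) and (c). It also gives
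\[
\dim H^i(X_k,\cE)=\crk(\tH^i)\,p^{k\delta}+O(p^{k(\delta-1)}).
\]
The $L^2$-Betti numbers of a lattice acting on $D$ vanish outside degree $d$ \cite{Bo,CG}. By L\"uck's approximation theorem \cite{Lu}, the left side is therefore $o(p^{k\delta})$ when $i\ne d$. The corank is then zero, and (b) follows.
\end{proof}

\section{Application of the congruence relation}

The Eichler--Shimura relation for Shimura varieties of Hodge type is due to Wu \cite{Wu}, following Xiao and Zhu. We use the following case of it.

\begin{theorem}\label{ES}
The Galois action on $H^i(X_k,\cE)$ is unramified outside $S$. If $v$ is a place of the reflex field above a good prime $\ell$, then the geometric Frobenius satisfies $P_\ell({\rm Frob}_v)=0$ on $H^i(X_k,\cE)$.
\end{theorem}

The relation is stated in \cite{Wu} for the compactly supported cohomology of the special fibre. This agrees with that of the generic fibre \cite{LSt}, and Poincar\'e duality gives the form above.

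\begin{prop}\label{field}
There is a number field $L$ such that, for all $j$ and $k$, every Tate class in $H^{2j}(X_k,\cE(j))$ is fixed by $\Gal_{L^{\rm ab}}$.
\end{prop}

\begin{proof}
Let $L_0$ be a finite Galois extension of $\Q$ that contains the reflex field and the $p$th roots of unity, splits $G$, and is such that $\Gal_{L_0}$ acts trivially on $H^*(X_0,\F_p)$. As $J/J_k$ is a $p$-group, the local system $\F_p[J/J_k]$ on $X_0$ is a successive extension of constant ones. It follows that $\Gal_{L_0}$ acts unipotently on $H^*(X_k,\F_p)$, and hence through a pro-$p$ group on $H^*(X_k,\cE(j))$.

By Theorem \ref{ES}, all these actions factor through the Galois group $\Delta$ of the maximal pro-$p$ extension of $L_0$ that is unramified at the finite places outside $S$. The Hermite--Minkowski theorem shows that $\Delta$ is topologically finitely generated. Let $\Delta'$ be the closed subgroup generated by the elements $\gamma^{r!}$ for $\gamma\in\Delta$. A finitely generated pro-$p$ group of finite exponent is finite, by Zelmanov's theorem \cite{Ze}, so $\Delta'$ is open. Let $L$ be its fixed field.

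Let $\cT\subset H^{2j}(X_k,\Qb_p(j))$ be the space of Tate classes. The group $\Delta$ acts on it through a finite quotient, so it is enough to show that $\tau(\Delta')$ is abelian for each irreducible constituent $\tau$ of $\cT$. The algebras $\cH_\ell$ for good $\ell$ have a common eigenvector in $\Hom_\Delta(\tau,\cT)$, so we may realize $\tau$ inside a Hecke eigenspace.

By the Chebotarev density theorem, every element of $\tau(\Delta)$ is the image of a Frobenius element at a place of $L_0$ above a prime $\ell\notin S$ that splits completely in $L_0$. Such a prime is good. Theorem \ref{ES} now shows that every element of $\tau(\Delta)$ has at most $r$ distinct eigenvalues.

An irreducible representation of a finite $p$-group is monomial, so $\Delta$ permutes the lines spanned by some basis of $\tau$. If $\gamma$ has a cycle of length $e$ on these lines, then all $e$th roots of some nonzero scalar are eigenvalues of $\tau(\gamma)$. Hence $e\le r$, and $\tau(\gamma^{r!})$ is diagonal. It follows that $\tau(\Delta')$ is diagonal.
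\end{proof}

\section{Bounding the contribution of a single eigenvalue}

Fix a ray and a good prime $\ell$. For $t\in\C$, let $h_n(t)$ be the sum of the dimensions of the generalized eigenspaces of $\cH_\ell$ on $H^d(X_0,V_n)\otimes\C$ whose parameters satisfy $P_\ell(\xi,t)=0$.

\begin{prop}\label{single}
We have $\sup_{t\in\C}h_n(t)=o(\dim V_n)$ as $n\to\infty$.
\end{prop}

We use two known results. First, when $\lambda$ is regular, the interior, cuspidal and $L^2$-cohomology of $X_0$ with coefficients in $V_\lambda$ coincide, and are concentrated in degree $d$; see \cite{LSc}.

The second is the Plancherel theorem in the weight aspect. Let $Z_\ell$ be the group of elements of $Z(\Q)$ that lie in the level subgroup of $X_0$ at all primes other than $\ell$. It is a discrete cocompact subgroup of $Z(\Q_\ell)$. There is a constant $c>0$ such that, for every $h\in\cH_\ell$,
\begin{equation}\label{planch}
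\lim_{n\to\infty}\frac{\operatorname{tr}\bigl(h\mid H^d_{\rm cusp}(X_0,V_n)\bigr)}{\dim V_n}=c\sum_{z\in Z_\ell}h(z).
\end{equation}
The right side consists of the central terms in Arthur's formula for the $L^2$-Lefschetz number \cite{Ar}, all other terms being $o(\dim V_n)$. See \cite{Sh} for groups with trivial centre, and \cite{Da} in general.

\begin{proof}[Proof of Proposition \ref{single}]
The quotient of $H^d(X_0,V_n)$ by its cuspidal part embeds in the cohomology of the Borel--Serre boundary. By Kostant's theorem, the latter is built from the cohomology of finitely many fixed arithmetic subgroups of proper Levi subgroups, with irreducible coefficients of highest weights $w(\lambda_n+\rho)-\rho$. A proper Levi subgroup has fewer than $\nu$ positive roots, so this part has dimension $O(n^{\nu-1})$. We may therefore restrict to cuspidal cohomology.

Let $\Omega\subset\widehat T/W$ be the compact set of parameters of unitary spherical representations. Let $m_n$ be the counting measure on $\Omega$ of the parameters occurring in $H^d_{\rm cusp}(X_0,V_n)$, divided by $\dim V_n$. The Hecke algebra is dense in $C(\Omega)$ by the Stone--Weierstrass theorem, so \eqref{planch} shows that $m_n$ converges weakly to a multiple $m_\infty$ of the spherical Plancherel measure of $G(\Q_\ell)/Z_\ell$.

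By Macdonald's formula \cite{Mac}, $m_\infty$ is the image of an absolutely continuous measure on the compact group of unitary parameters $\xi\in\widehat T$ that are trivial on $Z_\ell$. The identity component of this group contains the maximal compact subgroup of $\widehat T\cap\widehat G^{\rm der}$. Every $\beta\in W\mu$ is nontrivial on that subgroup, because $\mu$ is not central. Hence
\begin{equation}\label{null}
m_\infty\{\xi:P_\ell(\xi,t)=0\}=0\qquad\text{for every }t\in\C.
\end{equation}

If the proposition fails, there are $\eta>0$ and numbers $t_n$ such that $m_n\{\xi:P_\ell(\xi,t_n)=0\}\ge\eta$ along a subsequence. The $t_n$ are bounded because $\Omega$ is compact, so we may assume that $t_n\to t$. For any $\epsilon>0$, the closed set $\{\xi\in\Omega:|P_\ell(\xi,t)|\le\epsilon\}$ then has $m_n$-measure at least $\eta$ for large $n$ in the subsequence. Its $m_\infty$-measure is therefore at least $\eta$. Letting $\epsilon\to0$ contradicts \eqref{null}.
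\end{proof}

\section{$p$-adic control on characters}\label{control}

In this section $L$ is any number field containing the reflex field. We let $B\subset\tH^d$ be a closed subspace that is stable under $J$ and $\Gal_L$, and on which $\Gal_L$ acts through an abelian quotient that is unramified outside $S$. Define
\[
B_\lambda=(B\otimes V_\lambda)^J\cap\operatorname{im}\bigl(H^d(X_0,V_\lambda)\to(\tH^d\otimes V_\lambda)^J\bigr).
\]
This is a subquotient of $H^d(X_0,V_\lambda)$ as a representation of $\Gal_L$, and its constituents over $\Qb_p$ are characters.

\begin{prop}\label{characters}
There are a finite extension $L'/L$ and a constant $C$ such that, for every dominant $\lambda$, at most $C$ distinct characters of $\Gal_{L'}$ occur in $B_\lambda\otimes\Qb_p$.
\end{prop}

The input from $p$-adic Hodge theory is as follows. The representation $H^d(X_0,V_\lambda)$ is de Rham at the places above $p$, and for each embedding of the base field into $\Qb_p$ it has at most $|W|$ distinct Hodge--Tate weights. Indeed, the de Rham comparison theorem and Faltings's dual BGG decomposition index these weights by a subset of $W$; see \cite[\S5]{DLLZ} and \cite{LLZ}.

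\begin{proof}
Let $B^\circ$ be the unit ball of $B$. The group $(B^\circ/p^2)^J$ is finite by admissibility, so $\Gal_{L'}$ acts trivially on it for some finite extension $L'/L$.

Choose a lattice $V_\lambda^\circ\subset V_\lambda$ that is a representation of the group scheme $\cG$. By our choice of $J$, this group acts trivially on $V^\circ_\lambda/p^2$. We obtain a Galois equivariant injection
\[
(B^\circ\otimes V_\lambda^\circ)^J/p^2\hookrightarrow(B^\circ/p^2\otimes V^\circ_\lambda/p^2)^J=(B^\circ/p^2)^J\otimes V_\lambda^\circ/p^2.
\]
Thus $\Gal_{L'}$ acts trivially modulo $p^2$ on a lattice in $(B\otimes V_\lambda)^J$. Every character of $\Gal_{L'}$ that occurs in $B_\lambda$ therefore takes values in $1+p^2\overline\Z_p$, which is a torsion-free group.

Suppose that two such characters have the same Hodge--Tate weight for each embedding $L'\to\Qb_p$, and let $\chi$ be their ratio. As $\chi$ has all weights zero, it has finite image on inertia above $p$, by the theorem of Tate and Sen. It has finite image on the other inertia groups by local class field theory, and it is unramified outside $S$. Some power of $\chi$ is then everywhere unramified, so $\chi$ has finite order. As its image is torsion-free, $\chi$ is trivial. We may therefore take $C=|W|^{[L':\Q]}$.
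\end{proof}

\section{Summing over characters}

We now combine the last two sections. The following statement is more general than we need, as it covers all the cohomology on which the Galois group of a given number field acts through an abelian quotient.

\begin{theorem}\label{abelian}
For any number field $L$ containing the reflex field, the subspace of $H^d(X_k,\cE)$ fixed by $\Gal_{L^{\rm ab}}$ has dimension $O(p^{k(\delta-1)})$.
\end{theorem}

\begin{proof}
Let $B$ be the closure in $\tH^d$ of the union of the images of these subspaces. It is stable under $J$, $\Gal_L$ and the Hecke algebras. By continuity and Theorem \ref{ES}, the action of $\Gal_L$ on $B$ is abelian and unramified outside $S$, and $P_\ell({\rm Frob}_v)=0$ on $B$ whenever $v$ is a place of $L$ of degree one above a good prime $\ell$.

Choose a ray by applying Proposition \ref{rank} to $B$ and all the $\tH^b$. By that proposition and Corollary \ref{edge}(c),
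\begin{equation}\label{lower}
\dim B_{\lambda_n}=\crk(B)\dim V_n+O(n^{\nu-1}).
\end{equation}

Let $L'$ and $C$ be given by Proposition \ref{characters}. Choose a good prime $\ell$ that splits completely in $L'$, and a place $v$ of $L'$ above it. Then ${\rm Frob}_v$ has at most $C$ distinct eigenvalues on $B_{\lambda_n}$. It commutes with $\cH_\ell$, and each joint eigenvalue $(\xi,t)$ satisfies $P_\ell(\xi,t)=0$. As $B_{\lambda_n}$ is a Hecke subquotient of $H^d(X_0,V_n)$, Proposition \ref{single} gives
\[
\dim B_{\lambda_n}\le C\sup_t h_n(t)=o(\dim V_n).
\]

Comparing this with \eqref{lower}, we find that $\crk B=0$. Proposition \ref{rank}(a) now gives $\dim B^{J_k}\ll p^{k(\delta-1)}$, and the theorem follows from Corollary \ref{edge}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We must prove \eqref{goal}. If $2j\neq d$, it follows from Corollary \ref{edge}(b). If $2j=d$, apply Theorem \ref{abelian} to the field $L$ of Proposition \ref{field}. The Tate twist plays no role, because $L^{\rm ab}$ contains all roots of unity.
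\end{proof}

\section{Bounds for kernels in algebraic representations}\label{kernels}

This section proves Proposition \ref{rank}. The main point is the following lemma. We write an element of $\Lambda$ as a differential operator of infinite order on the big cell of the flag variety, and reduce it modulo $\varpi$ to an operator with constant coefficients. This is an elementary form of the microlocalization used in \cite{AW,Fu}.

\begin{lemma}\label{kernel}
If $f\in\Lambda$ is nonzero, there is a ray along which $\dim\ker(f\mid V_n)\ll n^{\nu-1}$.
\end{lemma}

\begin{proof}
We may assume that $f\in\cO[[J]]$. Let $\mathcal P\subset\cG$ be the Borel subgroup corresponding to the negative roots. We realize $V_\lambda$ as the space of regular functions $\phi$ on $\cG_\cE$ with $\phi(gb)=\lambda(b)^{-1}\phi(g)$ for $b\in\mathcal P$, under left translation.

Let $u(x)$, with $x=(x_1,\dots,x_\nu)$, parametrize the product of the positive root subgroups. The map $\phi\mapsto\phi(u(x))$ embeds $V_\lambda$ in $\cE[x]$. A monomial of degree $e$ has weight at least $e$ simple roots below $\lambda$, so the image consists of polynomials of degree at most $R=\langle\lambda,2\rho^\vee\rangle$.

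Let $\cO\langle x\rangle$ be the $p$-adic completion of $\cO[x]$. For $g\in J$, the point $g^{-1}u(x)\in\cG(\cO\langle x\rangle)$ is congruent to $u(x)$ modulo $p^2$. It therefore lies in the big cell, and we may write
\[
g^{-1}u(x)=u(x+p^2q_g(x))\,b_g(x),
\]
with $q_g\in\cO\langle x\rangle^\nu$, and with $b_g\in\mathcal P(\cO\langle x\rangle)$ congruent to $1$ modulo $p^2$. Both depend continuously on $g$. Taylor's formula gives
\[
f\phi=\sum_\alpha a_{\alpha,\lambda}(x)\,(p\partial)^\alpha\phi,\qquad
a_{\alpha,\lambda}=\frac{p^{|\alpha|}}{\alpha!}\int_J\lambda(b_g)^{-1}q_g^\alpha\,df(g)\in\cO\langle x\rangle.
\]
If $\lambda\equiv\lambda'$ modulo $p^e$, then $a_{\alpha,\lambda}\equiv a_{\alpha,\lambda'}$ modulo $p^e$ for all $\alpha$.

Regular functions on $\cG_\cE$ are dense in $C(J,\cE)$, so $f$ acts nontrivially on some $V_{\lambda_0}$. Let $\varpi^c$ be the largest power of $\varpi$ that divides every $a_{\alpha,\lambda_0}$, and take the ray $\lambda_n=\lambda_0+2np^{c+1}\rho$. Along this ray, the reductions $\bar a_\alpha$ of $\varpi^{-c}a_{\alpha,\lambda_n}$ modulo $\varpi$ are polynomials that do not depend on $n$, and they are not all zero. After an unramified extension of $\cE$, which does not change the dimensions of kernels, there is a point $z\in\cO^\nu$ such that
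\[
\Phi(y)=\sum_\alpha\bar a_\alpha(z)y^\alpha\in(\cO/\varpi)[[y_1,\dots,y_\nu]]
\]
is nonzero. Let $s$ be its order of vanishing at the origin.

Put $e_\alpha=(x-z)^\alpha/(p^{|\alpha|}\alpha!)$. Let $\cL\subset\cE[[x-z]]$ be the set of formal sums of the $e_\alpha$ with coefficients in $\cO$, and let $\cL_R$ be the span of those $e_\alpha$ with $|\alpha|\le R$. Writing $1_i$ for the $i$th unit vector, we have
\[
p\partial_i\,e_\alpha=e_{\alpha-1_i},\qquad(x_i-z_i)e_\alpha=p(\alpha_i+1)e_{\alpha+1_i},
\]
where the first expression is zero if $\alpha_i=0$. Hence any $a\in\cO\langle x\rangle$ preserves $\cL$, and acts on $\cL/\varpi$ as the scalar $a(z)$.

The module $\ker(f\mid V_n)\cap\cL_R$ is saturated in $\cL_R$, and the formulas above show that its reduction is killed by $\Phi(p\partial)$. The action of $\Phi(p\partial)$ on $\cL_R/\varpi$ is the transpose of multiplication by $\Phi$ on $(\cO/\varpi)[[y]]/(y)^{R+1}$. For $R\ge s$, the kernel of this multiplication map is $(y)^{R+1-s}/(y)^{R+1}$. Therefore
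\[
\dim\ker(f\mid V_n)\le\binom{R+\nu}{\nu}-\binom{R-s+\nu}{\nu}\ll R^{\nu-1}.
\]
As $R\ll n$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
For a finite dimensional continuous representation $V$ of $J$, we have $H^a(J,B\otimes V)=\Ext^a_\Lambda(B^*,V)$, and this vanishes for $a>\delta$. We claim that for each $B$ there are finitely many nonzero elements $f_i\in\Lambda$, independent of $V$, such that
\begin{equation}\label{ext}
\bigl|\dim\Ext^a_\Lambda(B^*,V)-c_a(B)\dim V\bigr|\le\sum_i\dim\ker(f_i\mid V)
\end{equation}
for $0\le a\le\delta$.

The module $B^*$ has a free submodule with torsion quotient, so the long exact sequence reduces the claim to the case of a finitely generated torsion module $M$. Choose an exact sequence
\[
0\to M'\to\bigoplus_i\Lambda/\Lambda f_i\to M\to0
\]
with all $f_i\ne0$. The module $M'$ is again finitely generated and torsion. The groups $\Ext^a_\Lambda(\Lambda/\Lambda f_i,V)$ are the kernel and cokernel of $f_i$ on $V$ for $a=0$ and $a=1$, and they vanish for $a>1$. Hence
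\[
\dim\Ext^a_\Lambda(M,V)\le\sum_i\dim\ker(f_i\mid V)+\dim\Ext^{a-1}_\Lambda(M',V),
\]
and \eqref{ext} follows by induction on $a$.

Harris's theorem \cite{Ha} states that the $J_k$-coinvariants of a finitely generated torsion $\Lambda$-module have dimension $O(p^{k(\delta-1)})$. In particular, this bounds the cokernel, and so the kernel, of each $f_i$ on $V=\cE[J/J_k]$. Part (a) follows from \eqref{ext} and Shapiro's lemma, as in \cite{CE}.

For (b), let $f$ be the product of all the $f_i$ that occur for the members of $\mathcal B$. It is nonzero because $\Lambda$ is a domain, and $\dim\ker(f_i\mid V)\le\dim\ker(f\mid V)$ for each $i$. The result follows from Lemma \ref{kernel}.
\end{proof}

\section{Picard modular surfaces}

We now prove Theorem \ref{picard}, and return to its notation. Let $v_0$ be the indefinite place, and let $X(\gn)$ be the Shimura variety of $U$ at principal level $K(\gn)$. It has $N\gn^{1+o(1)}$ connected components, each of volume $N\gn^{8+o(1)}$. The reciprocity map on components is induced by $x\mapsto x/\bar x$, which is surjective by Hilbert's Theorem 90. The components are therefore Galois conjugate, and have the same Picard number. We must show that $a^1(X(\gn))=N\gn^{7+o(1)}$.

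Fix a totally definite unitary group $U'$ in two variables for $E/F$. Fix also a Hecke character $\omega$ of $E$ that extends the quadratic character of $E/F$ and equals $z/|z|$ at each infinite place. We take $\Sigma$ to contain the places above $6$, the places where any of our data ramify, one nonsplit place $v_1$, and one split place $v_2$.

\subsection{The upper bound}

Rogawski \cite{Ro} partitions the automorphic spectrum of $U$ into packets indexed by parameters $\psi=\boxplus_i\,\Pi_i[n_i]$, where $\Pi_i$ is cuspidal on $GL_{m_i}(\A_E)$ and $\sum m_in_i=3$. Distinct packets have distinct systems of Hecke eigenvalues. The span of the algebraic classes is stable under the Hecke algebra, so it is the sum of its intersections with the parts of $H^2$ belonging to the various $\psi$. Blasius and Rogawski \cite{BR} prove that this intersection is zero when $\psi$ is cuspidal on $GL_3$.

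The count of Marshall and Shin \cite[Proposition 5.1 and \S7]{MS} shows that the parameters with given $(m_i,n_i)$ contribute $O_\epsilon(N\gn^{e+\epsilon})$ to the cohomology of $X(\gn)$, where
\[
e=3+\sum_in_i\binom{m_i+1}{2}.
\]
The endoscopic classification that they assume is Rogawski's theorem in the case of three variables. If $\psi$ is not cuspidal then $e\le7$, which gives the upper bound.

\subsection{The lower bound}

Call $\psi=\Pi\boxplus\chi$ \emph{balanced} if $\Pi$ is cuspidal on $GL_2(\A_E)$ with parameter $z/\bar z\oplus\bar z/z$ at each infinite place, and $\chi$ is a character of finite order. We use the following description of these packets from \cite[Chapters 12--14]{Ro}.

\begin{itemize}
\item Each member of a local packet carries a sign. A global member occurs with multiplicity one if the product of its signs is $1$, and does not occur otherwise.
\item The packet at $v_0$ consists of the discrete series of Hodge types $(2,0)$, $(1,1)$ and $(0,2)$. The sign of the second is opposite to that of the other two. At the other infinite places the packet consists of the trivial representation.
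\item At a split place, the packet consists of the representation of $GL_3$ induced from the local components of $\Pi$ and $\chi$.
\item At a nonsplit finite place where $\Pi$ comes from a discrete series representation of $U'$, both signs occur.
\end{itemize}

It follows that the finite part $\pi_f$ of a member of a balanced packet occurs in $H^2$ either once, with type $(1,1)$, or twice, with types $(2,0)$ and $(0,2)$. Let $A(\gn)\subset H^2(X(\gn),\C)$ be the sum of the spaces $\pi_f^{K(\gn)}$ of the first kind.

\begin{lemma}
The space $A(\gn)$ is spanned by algebraic classes.
\end{lemma}

\begin{proof}
The group $\operatorname{Aut}(\C)$ permutes the Hecke constituents of $H^2(X(\gn),\C)$ and preserves their multiplicities. It also preserves the set of balanced parameters. This follows from Clozel's theorem on conjugates of regular algebraic representations \cite[Th\'eor\`eme 3.13]{Cl}, applied to $\Pi|\cdot|^{1/2}$, whose infinity type is the same at every embedding. Hence $A(\gn)$ is defined over $\Q$. It has type $(1,1)$, so the Lefschetz theorem applies.
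\end{proof}

It remains to show that $\dim A(\gn)\gg_\epsilon N\gn^{7-\epsilon}$ for large $N\gn$. At each $v\in\Sigma$, fix an irreducible representation $\sigma_v$ of a compact open subgroup of $U'(F_v)$. At $v_1$ and $v_2$, choose $\sigma_v$ so that only supercuspidal representations contain it. Let $K'(\gn)$ be the principal congruence subgroup of $U'$ away from $\Sigma$.

Consider the automorphic representations $\tau$ of $U'$ that contain each $\sigma_v$ and have parameter $(z/\bar z)^{1/2}\oplus(z/\bar z)^{-3/2}$ at every infinite place. Let $d(\tau)$ be the dimension of the $K'(\gn)$-invariants in the part of $\tau$ away from $\Sigma$ and $\infty$. When $N\gn$ is large, the finite double coset space of $U'$ at this level has trivial stabilizers. The corresponding space of algebraic modular forms therefore has dimension proportional to the index of $K'(\gn)$. Each $\tau$ has multiplicity one, and the multiplicity of $\sigma_v$ in $\tau_v$ is bounded by uniform admissibility. Hence
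\begin{equation}\label{u2}
\sum_\tau d(\tau)\gg_\epsilon N\gn^{4-\epsilon}.
\end{equation}

Let $\Pi$ be the base change of $\tau$, twisted by $\omega$. It is cuspidal, because it is supercuspidal above $v_2$. As local packets for $U'$ have at most two members, at most $2^{|\Sigma|}$ of the $\tau$ with $d(\tau)\ne0$ give the same $\Pi$.

Next, let $\theta$ be an automorphic character of $U(1)$ that is trivial at infinity and on the principal congruence subgroup of level $\gn$. There are $\gg_\epsilon N\gn^{1-\epsilon}$ of these. If we put $\chi(x)=\theta(x/\bar x)$, then $\psi=\Pi\boxplus\chi$ is a balanced parameter.

At each $v\in\Sigma$, the components $\tau_v$ and $\chi_v$ lie in finitely many Bernstein components. Transfer is compatible with parabolic induction, so the same is true of the members of the local packets of $\psi$. We may therefore choose $K_v$, independently of $\gn$, so that all of these members have nonzero $K_v$-fixed vectors.

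For each $\psi$, choose $\pi_f$ in its packet to be unramified away from $\Sigma$ and $\gn$, and choose the sign at $v_1$ so that $\pi_f$ contributes to $A(\gn)$. At $v\mid\gn$, the representation $\pi_v$ is induced from a parabolic of type $(2,1)$, whose index modulo $\gn_v$ is at least $N\gn_v^2$. This gives $\dim\pi_f^{K(\gn)}\ge N\gn^2d(\tau)$. Summing over $\theta$ and $\tau$ and applying \eqref{u2}, we obtain
\[
\dim A(\gn)\gg_\epsilon N\gn^2\cdot N\gn^{1-\epsilon}\cdot N\gn^{4-\epsilon}.
\]
This completes the proof of Theorem \ref{picard}. \qed

\end{document}
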